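\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}
\title[Local smoothing without curvature or smoothness]
{Critical local smoothing estimate for convex cones without curvature or smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}
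\subjclass[2020]{Primary: 42B15; Secondary: 35L15, 14P10}
\keywords{Local smoothing; convex cone; square function; semialgebraic set}

\begin{abstract}
We prove the local smoothing estimate at the critical exponent $p=\frac{2n}{n-1}$,
with an arbitrarily small loss of derivatives, for $e^{it\phi(D)}$, where $\phi$ is
the gauge of a tame convex body in $\R^n$, $n\ge2$. Neither curvature nor
differentiability is assumed. The class contains all smooth convex bodies, their
polars, and all convex bodies definable in an o-minimal structure. We also obtain
the critical square function and cone multiplier estimates for the corresponding cones.
\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge2$ and let $\phi$ be a real function on $\R^n$, homogeneous of degree one.
The Cauchy problem
\[
\partial_tu=i\phi(D)u,\qquad u(\cdot,0)=f
\]
is solved by $u=e^{it\phi(D)}f$, and $\phi(\xi)=|\xi|$ gives the half-wave operator.
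For smooth $\phi$, a loss of $(n-1)|\frac12-\frac1p|$ derivatives suffices to control
$u$ in $L^p$ at a fixed time \cite{SSS}. Sogge \cite{So} predicted how much of this
loss is recovered by integrating in time.

\begin{conjecture}[Local smoothing conjecture]\label{conj}
Let $\phi(\xi)=|\xi|$. For $2\le p<\infty$,
\begin{equation}\label{LS}
\|e^{it\phi(D)}f\|_{L^p(\R^n\times[1,2])}\lesssim\|f\|_{L^p_s(\R^n)},
\qquad s>\max\Big\{0,\frac{n-1}2-\frac np\Big\}.
\end{equation}
\end{conjecture}

The decisive exponent is $p_c=\frac{2n}{n-1}$. The decoupling method of Wolff \cite{Wo}
and Bourgain--Demeter \cite{BD} gives \eqref{LS} for $p\ge\frac{2(n+1)}{n-1}$, and
Guth--Wang--Zhang \cite{GWZ} settled the case $n=2$. For $n\ge3$, Gao--Liu--Miao--Xi
\cite{GLMX} obtained estimates beyond decoupling for all smooth symbols whose Hessian
has $n-1$ positive eigenvalues, and Gan--He--Li--Wu \cite{GHLW} proved \eqref{LS} for
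such symbols in the range $p\ge2+\frac8{3n}+O(n^{-2})$. In October 2026, OpenAI
\cite{OAI} proved Conjecture \ref{conj} in every dimension; see \cite{Wa} for an
exposition. That proof rests on an exact conservation law for the quadratic cone.
Temur \cite{Te} deduced from it the square function estimate for the light cone and for
elliptic quadrics. In the plane, Deng--Li--Liu \cite{DLL} treated semialgebraic symbols,
and Seeger--Ziesler \cite{SZ} had earlier treated Bochner--Riesz means for convex domains.

The purpose of this paper is to show that, for a large class of convex symbols, the
critical estimate requires neither a quadric, nor curvature, nor smoothness.
Let $\Omega\subset\R^n$ be a compact convex body with the origin in its interior,
and let $\phi(\xi)=\inf\{\lambda>0:\xi\in\lambda\Omega\}$ be its gauge. A semialgebraic
set has \emph{complexity} at most $E$ if it is a Boolean combination of at most $E$
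polynomial inequalities of degree at most $E$.

\begin{definition}\label{tame}
The body $\Omega$ is \emph{tame} if for every $\e>0$ there is $E$ such that, for each
$0<\delta<1$, the set $(1-\delta)\Omega$ lies in the convex hull of at most
$E\delta^{-\e}$ compact semialgebraic subsets of $\Omega$ of complexity at most $E$.
\end{definition}

\begin{theorem}\label{main}
Let $\phi$ be the gauge of a tame convex body in $\R^n$, $n\ge2$. Then, for
$2\le p\le\frac{2n}{n-1}$ and every $\e>0$,
\[
\|e^{it\phi(D)}f\|_{L^p(\R^n\times[1,2])}\le C\|f\|_{L^p_\e(\R^n)}.
\]
If $\phi$ is smooth away from the origin, then \eqref{LS} holds for all $2\le p<\infty$.
\end{theorem}

Taylor expansion on cubes of side $\delta^{\e/C}$ shows that $\Omega$ is tame whenever,
for every $k$, it is the convex hull of finitely many $C^k$ images of cubes of a fixed
dimension. Thus Theorem \ref{main} covers the following symbols, to each of which a
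linear function may be added.
\begin{itemize}
\item Every smooth convex homogeneous symbol, with no lower bound on the curvature and
no finite type condition. This includes the homogeneous convex symbols of \cite{GLMX}.
\item The support function of every convex body with smooth boundary.
\item Every gauge definable in an o-minimal structure, by the parametrization theorem
of \cite{PW}. Examples are all $\ell^r$ and Schatten norms, $1\le r\le\infty$, and, by
\cite{Ga}, the largest characteristic root of any homogeneous hyperbolic polynomial that
depends essentially on all its variables. The characteristics may have any multiplicity.
\end{itemize}
The range $p\le p_c$ cannot be enlarged, since $|\xi|$ is one of these symbols.

Theorem \ref{main} is a consequence of a square function estimate. We say that a
function $F$ on $\R^{n+1}$ has \emph{spectrum over} $\theta\subset\R^n$ if $\widehat F$
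is supported in $\{\lambda(\xi,1):\xi\in\theta,\ \frac14\le\lambda\le4\}$. For $\xi$ in
the interior of $\Omega$, let $M(\xi)=(\Omega-\xi)\cap(\xi-\Omega)$. The sets
$\xi+M(\xi)$ are the Macbeath regions of $\Omega$. For the ball they are the usual caps.

\begin{theorem}\label{square}
Let $\Omega$ be tame and $0<\delta<1$. Suppose that $\delta\le1-\phi(\xi_\nu)\le2\delta$
and that the sets $\xi_\nu+\frac1{10n}M(\xi_\nu)$ are disjoint. If $F_\nu$ has spectrum
over $\theta_\nu=\xi_\nu+\frac12M(\xi_\nu)$, then for every $\e>0$,
\[
\Big\|\sum_\nu F_\nu\Big\|_{L^{p_c}(\R^{n+1})}\le C_{\Omega,\e}\,\delta^{-\e}
\Big\|\Big(\sum_\nu|F_\nu|^2\Big)^{1/2}\Big\|_{L^{p_c}(\R^{n+1})}.
\]
\end{theorem}

\begin{corollary}\label{cone}
Let $\Omega$ be tame, $\alpha>0$, $|\frac1p-\frac12|\le\frac1{2n}$ and
$\chi\in C_c^\infty(\R^{n+1})$. Then $(\lambda-\phi(\xi))_+^\alpha\chi(\xi,\lambda)$ is a
Fourier multiplier on $L^p(\R^{n+1})$, and $(1-\phi(\xi))_+^\alpha$ is a Fourier
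multiplier on $L^p(\R^n)$.
\end{corollary}

Two difficulties have to be overcome. First, near a singular stratum the boundary of
$\Omega$ need not resemble a quadric at any scale. The supporting hyperplanes may touch
the stratum to high order, as happens for the cone of nonnegative polynomials. We prove a
dichotomy for an arbitrary semialgebraic $W\subset\partial\Omega$. At each point, either
some hyperplane has definite second order contact with $W$, or the point shares its
Macbeath region with a point of a set of lower dimension. This permits an induction on
$\dim W$.

Second, the hyperplanes just mentioned need not support $\Omega$, so they do not
correspond to rays of the equation. With unrestricted directions we would only reach
the exponent $\frac{2(n+1)}n$. We show that the hyperplanes can be chosen to support one
of logarithmically many dilates of $\Omega$. We then construct $L^n$ weights adapted to
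any polynomial $(n-1)$-parameter family of directions.

Two analytic ideas come from \cite{OAI}, as presented in \cite{Wa}: the quaternionic
Monge--Amp\`ere equation with a degenerate background, and the conserved current in
Step 2 of Proposition \ref{par}. We reprove what we need. The Monge--Amp\`ere equation
is used here to majorize a weight, which makes the subsequent estimates linear and stable
under perturbation. The integrations by parts in Section \ref{s3} follow B{\l}ocki
\cite{Bl}, and repeated approximation by quadrics goes back to Pramanik--Seeger \cite{PS}.
Passing to lower-dimensional degeneracy sets is a familiar step in decoupling; see
Li--Yang \cite{LY}. Our argument does not treat convex bodies that are not tame, or cones
with curvatures of both signs.

Section \ref{s2} collects preliminaries. The weights are constructed in Section \ref{s3}
and used in Section \ref{s4} to treat nearly parabolic configurations. Section \ref{s5}
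contains the geometric lemma, and Section \ref{s6} the induction. The results above are
proved in Section \ref{s7}.

\smallskip
\noindent{\bf Notation.}
From now on $p=p_c$, so that $(p/2)'=n$. The parameter $R$ is large, and
$X\lessapprox Y$ means $X\lesssim(\log R)^CY$. A constant $C$ in an exponent depends only
on $n$. Other constants may also depend on $\e$ and on bounds for complexities and
degrees. We identify $z=(x,t)\in\R^{n+1}$ with the affine function $z[\xi]=x\cdot\xi+t$,
and write $\one=(0,1)$.

Put $\omega(z)=(1+|z|^2)^{-5n}$. Given a norm $\|\cdot\|_T$ on $\R^{n+1}$, choose a linear
map $A$ with $|Az|\sim\|z\|_T$, and set $\omega_T(z)=|\det A|\,\omega(Az)$. Then
$\omega_T*\omega_T\sim\omega_T$, and derivatives of $\omega_T$ along $T$-unit vectors are
$O(\omega_T)$. If $m$ is a bump function adapted to a bounded dilate of the dual unit
ball, then
\begin{equation}\label{lc}
|m(D)F|^2\lesssim\omega_T*|F|^2.
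\end{equation}

\section{Preliminaries}\label{s2}

\subsection{Metrics on a convex body}
Let $B_1\subset\Omega\subset B_E$, and let $\Omega^*$ be the set of affine functions
$\ell\ge0$ on $\Omega$ with $\ell[0]=1$. For $\xi,\xi'\in\Omega$ and $s\ge1$ define
\[
\|v\|_{\xi,s}=\sup_{\ell\in\Omega^*}\frac{|\nabla\ell\cdot v|}{\ell[\xi]+1/s},\qquad
d_s(\xi,\xi')=\sup_{\ell\in\Omega^*}\Big|\log\frac{\ell[\xi']+1/s}{\ell[\xi]+1/s}\Big|.
\]
For $s=\infty$ and interior $\xi$, the unit ball of this norm is $M(\xi)$.
The definitions give, for $K\ge1$,
\begin{equation}\label{m1}
|v|\lesssim\|v\|_{\xi,s}\lesssim s|v|,\qquad
\|v\|_{\xi,s}\le\|v\|_{\xi,Ks}\le K\|v\|_{\xi,s},\qquad d_s\le d_{Ks}.
\end{equation}
If $d=d_s(\xi,\xi')$, then $\|\cdot\|_{\xi',s}\le e^d\|\cdot\|_{\xi,s}$ and
$\|\xi'-\xi\|_{\xi,s}\le e^d-1$. Conversely, $d\le2\|\xi'-\xi\|_{\xi,s}$ when this norm is
at most $\frac12$. Hence, for $r\le1$,
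\begin{equation}\label{m2}
\text{a set of bounded $d_s$-diameter splits into $O((K/r)^n)$ sets of
$d_{Ks}$-diameter at most $r$.}
\end{equation}

\subsection{Semialgebraic sets}
We use the following facts \cite{BCR,vdD}. Sets given by first order formulas, closures,
choice functions and $C^k$ cell decompositions are semialgebraic, with complexity bounded
in terms of that of the data. Semialgebraic maps do not increase dimension, and
$\dim(\overline X\setminus X)<\dim X$. We also use the Yomdin--Gromov lemma \cite{Bu}:
a compact semialgebraic subset of the unit cube, of dimension $j$, is covered by the
images of boundedly many maps on $[0,1]^j$ with $C^k$ norm at most one. The bound depends
only on $k$, the dimensions and the complexity.

A \emph{chart} is a map $G=(\Gamma,1):\C^{n-1}\to\C^{n+1}$, where $\Gamma$ is a real
polynomial map of bounded degree with bounded coefficients.

\begin{lemma}\label{charts}
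Let $\Omega$ be semialgebraic of bounded complexity and let $\e>0$. There are $O(R^\e)$
charts with the following property. Every affine $\ell$ with $\ell[0]=1$ and
$-\min_\Omega\ell\in\{0,1,\frac12,\frac14,\dots\}$ is within $R^{-100}$ of $G(\eta)$, for
one of these charts and some real $|\eta|\le1$.
\end{lemma}

\begin{proof}
If $\min_\Omega\ell=-\delta$, then $-\nabla\ell/(1+\delta)$ lies on the boundary of the
polar body. Parametrize this boundary by the Yomdin--Gromov lemma with $k\gg n/\e$, and
take Taylor polynomials on cubes of side $R^{-\e/n}$. Only $O(\log R)$ values of $\delta$
need to be distinguished.
\end{proof}

The next lemma is standard; compare \cite{KP}.

\begin{lemma}\label{regular}
Let $X\subset B_E$ have dimension at most $j$, and let $f$ be a bounded vector-valued
function on $X$, both semialgebraic of bounded complexity. Fix $k$. There are a compact
$Z\subset\overline X$ of bounded complexity with $\dim Z<j$, and $O(1)$ graphs
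$u\mapsto\xi(u)\in X$ over open subsets of coordinate $j$-planes, with
$|D\xi|\lesssim1$, such that the following holds for all $K\ge1$. Each point of $X$ at
distance at least $1/K$ from $Z$ equals $\xi(u_0)$ for a graph that is defined for
$|u-u_0|\le c/K$ and satisfies there
\[
|\partial^\alpha\xi|+|\partial^\alpha(f\circ\xi)|\lesssim K^{|\alpha|},\qquad|\alpha|\le k.
\]
\end{lemma}

\begin{proof}
Sort the smooth points of $X$ according to the coordinate plane onto which the tangent
plane projects with the largest Jacobian. By cell decomposition, $X$ is the union of a set
of dimension less than $j$ and $O(1)$ graphs with $|D\xi|\lesssim1$. We may arrange that
on each graph all partial derivatives of order at most $k+1$ of the components of
$\xi$ and $f\circ\xi$ exist and have constant sign. Let $Z$ be the closure of the union
of the lower-dimensional set and the frontiers of the graphs. The bound on $D\xi$ gives
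the assertion about the domain. If $\partial_ig$ is monotone on the segment from
$u-\rho e_i$ to $u+\rho e_i$, then $|\partial_ig(u)|\le2\rho^{-1}\sup|g|$. Apply this
repeatedly.
\end{proof}

\subsection{The quaternionic Hessian}
For a complex vector $X$, write $|X|^2u$ for the real Hessian of $u$ evaluated at
$(X,\overline X)$. The coefficients of $X$ are not differentiated. Identify $\mathbb H^m$
with $\{(Z,Y)\in\C^m\times\C^m\}$, so that the quaternionic line through $(\overline B,A)$
is the complex span of $(\overline B,A)$ and $(-\overline A,B)$. The quaternionic Hessian
$\Hess u$ of a real function $u$ is the hyperhermitian form whose value at
$(\overline B,A)$ is
\begin{equation}\label{hess}
|A\cdot\partial_Y+\overline B\cdot\partial_Z|^2u+|B\cdot\partial_Y-\overline A\cdot\partial_Z|^2u.
\end{equation}
We call $u$ \emph{plurisubharmonic} if $\Hess u\ge0$. The Moore determinant of such a form
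is the product of its $m$ eigenvalues. Its polarization is denoted by
$\det(H_1,\dots,H_m)$, and an exponent indicates a repeated argument. We need two results.

\smallskip
\noindent(Q1) (Alesker \cite{Al}.) The polarized determinant is nonnegative on nonnegative
forms. The integral $\int u_0\det(\Hess u_1,\dots,\Hess u_m)$ is symmetric in the smooth
functions $u_0,\dots,u_m$ if one of them has compact support. Consequently, for
plurisubharmonic $u_2,\dots,u_m$, the operator $u\mapsto\det(\Hess u,\Hess u_2,\dots)$
has the form $\operatorname{div}(a\nabla u)$, with $a$ real symmetric and nonnegative.

\smallskip
\noindent(Q2) (Zhu \cite{Zhu}.) Let $\mathcal O\subset\mathbb H^m$ be a smooth bounded
domain with a strictly plurisubharmonic defining function. For smooth $f>0$ on
$\overline{\mathcal O}$ and smooth boundary data, the equation $\det\Hess u=f$ has a
plurisubharmonic solution $u\in C^\infty(\overline{\mathcal O})$ with those data.

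\smallskip
Suppose that $u,v$ are smooth and plurisubharmonic, $\det\Hess u>\det\Hess v$, and
$u\le v$ on the boundary. Then $u\le v$, since at an interior maximum of $u-v$ we would
have $0\le\Hess u\le\Hess v$. We refer to this as the comparison principle.

\section{Weights and maximal estimates}\label{s3}

Let $q\mapsto\Theta(q)\in\C^{n+1}$ be holomorphic. A function $\psi(z,q)\ge0$ is
\emph{admissible for} $\Theta$ if, for all complex vectors $\alpha,\beta$,
\begin{equation}\label{adm}
\big|\alpha\cdot\partial_q+\tfrac12\overline{\Theta'\beta}\cdot\nabla_z\big|^2\psi
+\big|\beta\cdot\partial_q-\tfrac12\overline{\Theta'\alpha}\cdot\nabla_z\big|^2\psi\le0
\end{equation}
in the sense of distributions. The left side is then a nonpositive form with measure
coefficients, so $\alpha,\beta$ may be allowed to depend smoothly on the point. The
condition is preserved by convolution in $z$ with a nonnegative kernel, and by holomorphic
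substitutions in $q$. For $\beta=0$ it reads
\begin{equation}\label{adm0}
|\alpha\cdot\partial_q|^2\psi\le-\tfrac14|\Theta'\alpha\cdot\nabla_z|^2\psi.
\end{equation}
In this section $G=(\Gamma,1)$ is a fixed chart, $q=(\sigma,\zeta)\in\C\times\C^{n-1}$ and
$\Theta(q)=\sigma G(\zeta)$.

\begin{proposition}\label{major}
Let $0\le g\in L^n(\R^{n+1})$. There is a bounded admissible function $\psi_0$ on
$\R^{n+1}\times\{|\sigma|<2R^{10},\ |\zeta|<11\}$ such that $\psi_0\gtrsim g*\omega$ for
$|q|\le1$, and
\[
\iint_{|q|\le2}\psi_0^n\lesssim\log R\int g^n,\qquad
\iint_{|q|\le2}\frac{\psi_0^n}{(1+|t|)^5}\lesssim\int\frac{g^n}{1+|t|}.
\]
\end{proposition}

\begin{proof}
Normalize so that $0<g_1:=g*\omega\le1$. We work in $\mathbb H^{2n}$, with
$Y=(y,\sigma,\zeta)\in\C^n\times\C\times\C^{n-1}$ and
$z=\operatorname{Re}(Z_1,\dots,Z_{n+1})$. Let $z'$ denote the other real components of $Z$.
Put $\kappa=y-\sigma\Gamma(\zeta)$. Then $(\kappa,q)$ are holomorphic coordinates in $Y$
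with Jacobian one, and $H_0=\Hess|\kappa|^2$ is nonnegative of rank $n$. For large $L$ let
\[
\mathcal O=\big\{L^{-2}(|Z|^2+|\kappa|^2)+R^{-22}|\sigma|^2+|\zeta|^2/400<1\big\}.
\]
By (Q2), solve
\[
\det\Hess u=f:=\big(g_1e^{-|\sigma|^2}\big)^n\ \text{ in }\mathcal O,\qquad
u=|\kappa|^2\ \text{ on }\partial\mathcal O.
\]
Set $H=\Hess u$ and $\psi=|\kappa|^2-u$. The comparison principle gives
\[
0\le\psi\le C_R\big(1-R^{-22}|\sigma|^2-|\zeta|^2/400\big),
\]
with $C_R$ independent of $L$.

Let $P_0$ be a point with $|q|\le1$ and $|Z|+|\kappa|\le L/2$. On the unit ball about
$P_0$ in the coordinates $P=(Z,\kappa,q)$, compare $u$ with
$|\kappa|^2+cg_1(P_0)(|P-P_0|^2-1)$. The Hessian of this function has $n$ eigenvalues of
size $O(cg_1(P_0))$, and the others are $O(1)$. For small $c$ its determinant is less
than $f$. Hence $\psi(P_0)\ge cg_1(P_0)$.

Next let $\rho(t,\sigma)$ be smooth, subharmonic on $\R^3$, and nonpositive on
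$\mathcal O$. It depends on one quaternionic coordinate, so $H_\rho=\Hess\rho\ge0$. For any
operator $\mathsf L$ as in (Q1), Green's formula and the sign of the normal derivative of
$\psi$ give
\begin{equation}\label{green}
0\le\int_{\mathcal O}\psi\,\mathsf L\rho\le\int_{\mathcal O}|\rho|\,(-\mathsf L\psi).
\end{equation}
For $m\ge2$ the function $\psi^m$ vanishes to second order on $\partial\mathcal O$, and
$\mathsf L\psi^m\ge m\psi^{m-1}\mathsf L\psi$. Therefore
\begin{equation}\label{green2}
\int\psi^m\mathsf L|\zeta|^2=\int(|\zeta|^2-400)\,\mathsf L\psi^m
\le m\int(400-|\zeta|^2)\,\psi^{m-1}(-\mathsf L\psi).
\end{equation}
Let $H_1=\Hess|\zeta|^2$ and $I_k=\int\psi^{n-k}\det(H_0^n,H^k,H_1^{n-1-k},H_\rho)$.
A polarized determinant containing $H_0$ more than $n$ times vanishes. So in the presence
of $H_0^n$ we may replace $-\Hess\psi=H-H_0$ by $H$. Now \eqref{green2} gives
$I_k\lesssim I_{k+1}$ for $k\le n-2$, and \eqref{green} gives
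$I_{n-1}\le\int|\rho|\det(H_0^n,H^n)$. By \eqref{green} again, this last integral does not
decrease when one $H_0$ at a time is replaced by $H$. Since
$\det(H_0^n,H_1^{n-1},H_\rho)$ is a positive constant times $\Delta\rho$, we obtain
\begin{equation}\label{blocki}
\int_{\mathcal O}\psi^n\Delta\rho\lesssim\int_{\mathcal O}|\rho|f.
\end{equation}
We use this with $\rho=\log\frac{1+|\sigma|^2}{1+R^{22}}$ and with
$\rho=-(1+t^2+|\sigma|^2)^{-1/2}$.

Average $\psi$ in $(z',\kappa)$ against a smooth probability density adapted to the ball
of radius $L/4$, and let $\psi_0$ be a weak-$*$ limit as $L\to\infty$. The pointwise bounds
persist, and \eqref{blocki} with Jensen's inequality gives the integral bounds. Finally,
given $\alpha,\beta$, let $A,B$ be the corresponding tangent vectors to
$\{\kappa=\text{const}\}$. The form $H_0$ vanishes at $(\overline B,A)$, so
$\Hess\psi\le0$ there. By \eqref{hess}, this is \eqref{adm} apart from terms containing a
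$z'$ derivative. After averaging, those terms tend to zero as distributions.
\end{proof}

Let $\mu$ be a smooth probability density adapted to the ball $|e|\le R^{-100}$ in $\C^n$.
Set
\begin{equation}\label{psi}
\psi_1=\omega*\psi_0,\qquad\psi(z,q)=\int\psi_1(z,q+e)\,d\mu(e),\qquad\bar\psi(z)=\psi(z,0).
\end{equation}
The shifted function $\psi_1(z,q+e)$ is admissible for $\Theta(q+e)$. This map differs from
$\Theta(q)$ by $O(R^{-90})$, together with its derivatives. By \eqref{adm0},
$\Delta_q\psi_1\lesssim R^{20}\psi_1$. The weak Harnack inequality on balls of radius
$\sim R^{-100}$ then gives $|\nabla_q\psi|\lesssim R^{100}\psi$.

\begin{lemma}\label{disc}
Let $v>0$ be smooth on the disc of radius $4$ in $\C$, with $\Delta v\lesssim v$ and
$|\nabla v|\lesssim R^Cv$. Then $\sup v\lesssim\log R\,\inf v$ on the closed unit disc.
\end{lemma}

\begin{proof}
The circular means of $v$ about a point of the unit disc satisfy $m''+m'/r\le C_1m$ for
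$r\le2$. Let $I\sim1$ be the regular solution of the corresponding equation. Then $m/I$ is
a nonnegative concave function of the variable $\int dr/(rI^2)$. Hence
$m(R^{-C})\lesssim\log R\;m(r)$ for $\frac12\le r\le1$. The left side is comparable to the
value of $v$ at the center. Average in $r$ and use the weak Harnack inequality.
\end{proof}

\begin{lemma}\label{compare}
Let $\|z\|_T\lesssim|z|$, $|\sigma|\le R^9$, $|\zeta|\le2$ and
$L=1+\|\sigma G(\zeta)\|_T$. Then
\[
L^{-C}\,\omega_T*\bar\psi\lessapprox\omega_T*\psi(\cdot,\sigma,\zeta)
\lessapprox L^C\,\omega_T*\bar\psi.
\]
\end{lemma}

\begin{proof}
At the cost of $L^C$ we may divide the norm by $L$. By \eqref{adm0}, Lemma \ref{disc} then
applies to $\alpha\mapsto\omega_T*\psi(z,\alpha\sigma,\zeta)$. It also applies to
$\alpha\mapsto\omega_T*\psi(z,0,\alpha\zeta)$.
\end{proof}

Taking the Euclidean norm and using Proposition \ref{major}, we find
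\begin{equation}\label{barpsi}
g*\omega\lesssim\bar\psi,\qquad\|\bar\psi\|_n\lessapprox\|g\|_n,\qquad
\|\bar\psi(\cdot,0)\|_{L^n(\R^n)}^n\lessapprox\int\frac{g^n}{1+|t|}.
\end{equation}

A norm is \emph{adapted to} $(G,s)$ if $|z|/s\lesssim\|z\|_T\lesssim|z|$ and
$\|sG(\eta)\|_T\lesssim1$ for some real $|\eta|\le2$. Let $\cM_sg$ be the supremum of
$\omega_T*g$ over these norms, and let $\cM g=\sup_{1\le s\le R^3}\cM_sg$.

\begin{lemma}\label{max}
For $g\ge0$ and $1\le s\le R^3$,
\[
\|\cM g\|_{L^n(\R^{n+1})}\lessapprox\|g\|_n,\qquad
\|\cM_sg(\cdot,0)\|_{L^n(\R^n)}\lessapprox s^{-1/n}\|g\|_n.
\]
\end{lemma}

\begin{proof}
Fix $z$, a real $|\eta|\le2$, and $1\le r\le R^9$. By \eqref{adm0}, the function
$v(t,\sigma)=\psi(z+tG(\eta),\sigma,\eta)$ satisfies $\Delta_{t,\sigma}v\lesssim R^{-90}v$.
Let
\begin{equation}\label{bump}
b(t)=(4-t^2)_+^4,\qquad\text{so that }b''\ge-Cb.
\end{equation}
Then $V(\sigma)=r^{-1}\int b(t/r)v(t,\sigma)\,dt$ satisfies $\Delta V\lesssim r^{-2}V$.
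By Lemma \ref{disc} and the mean value inequality in $\R^3$, we have
$V(0)\lessapprox v(0,0)$. Together with Lemma \ref{compare}, this yields
\begin{equation}\label{ray}
\frac1r\int_{-r}^r\bar\psi(z+tG(\eta))\,dt\lessapprox\bar\psi(z).
\end{equation}

We may replace $g$ by $g*\omega$, so that it is essentially constant on unit balls. By
\eqref{barpsi} and \eqref{ray}, the maximal average over these segments is bounded on
$L^n(\R^{n+1})$ with a logarithmic loss. Permuting coordinates and using linear charts,
we get the same for segments in all directions of $\{t=0\}$. Now fix $r$, and split $g$
into pieces on which $1+|t|\sim r'\lesssim r$. By the last part of \eqref{barpsi}, such a
piece contributes $\lessapprox(r'/r)(r')^{-1/n}\|g\|_n$ to the $L^n$ norm of the maximal
average of length $r$ on $\{t=0\}$. The sum is $\lessapprox r^{-1/n}\|g\|_n$.

For an adapted norm,
\begin{equation}\label{prod}
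\|(x,0)+tG(\eta)\|_T\sim\|(x,0)\|_T+|t|/s.
\end{equation}
So $\omega_T$ is dominated by a convolution of $n+1$ one-dimensional kernels with quadratic
decay. One of them lies along $G(\eta)$ and has length $s$. The others lie in $\{t=0\}$ and
have length $O(s)$. Apply the preceding bounds in succession, the one along $G(\eta)$ last.
The dyadic tails of the kernels are summed by using these bounds with $2^kR$ in place of $R$.
\end{proof}

\section{Square function estimate for parabolic families}\label{s4}

Let $N=N(n)$ be a sufficiently large integer, let $1\le j\le n-1$, and suppose $K^N\le R$.

\begin{definition}\label{defpar}
A finite family of sets $\theta\subset B_E$ is \emph{$K$-parabolic for the chart $G$} if
there exist
\begin{itemize}
\item a number $s$ with $K^N\le s\le R^2$;
\item a real polynomial map $\gamma:\C^j\to\C^{n-1}$ of bounded degree, with
$|\gamma(0)|\le1$ and all other coefficients $O(K^{-N})$;
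\item $K^{-1/2}$-separated points $\zeta_\theta$ in the unit ball of $\R^j$;
\end{itemize}
such that each $\xi\in\theta$ has a point $\zeta_\xi\in\R^j$ with
$|\zeta_\xi-\zeta_\theta|\le K^{-1/2}$ and
\begin{equation}\label{parab}
sG(\gamma(\zeta))[\xi]=|\zeta-\zeta_\xi|^2+O(K^{-N})\qquad(\zeta\in\R^j,\ |\zeta|\le1).
\end{equation}
\end{definition}

\begin{proposition}\label{par}
Let $\mathcal F_1,\mathcal F_2,\dots$ be $K$-parabolic families for the same chart $G$. The
data $s,\gamma$ may vary with the family. If $F_{i,\theta}$ has spectrum over
$\theta\in\mathcal F_i$, then
\[
\Big\|\Big(\sum_i\Big|\sum_{\theta\in\mathcal F_i}F_{i,\theta}\Big|^2\Big)^{1/2}\Big\|_p
\lessapprox\Big\|\Big(\sum_i\sum_{\theta\in\mathcal F_i}|F_{i,\theta}|^2\Big)^{1/2}\Big\|_p.
\]
\end{proposition}

\begin{proof}
Given $g\ge0$ in $L^n$, form $\psi$ as in \eqref{psi}. By duality, \eqref{barpsi} and Lemma
\ref{max}, it suffices to prove for a single family that $F=\sum F_\theta$ satisfies
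\begin{equation}\label{goal}
\int g|F|^2\lessapprox\mathcal E:=\sum_\theta\int(\cM\cM\bar\psi)\,|F_\theta|^2.
\end{equation}
We may assume $K\ge\log^3R$, as otherwise Cauchy--Schwarz suffices.

\smallskip
\noindent{\bf Step 1: the quadratic model.}
Introduce the norms
\[
\|z\|_0=\sup_{\xi\in\bigcup\theta}|z[\xi]|+\frac{|z|}s,\qquad
\|z\|_\theta=\sup_{\xi\in\theta}|z[\xi]|+\frac{|z|}{Ks},
\]
with kernels $\omega_0$ and $\omega_\theta$. They are adapted to $(G,s)$ and $(G,Ks)$
respectively. Put $\Psi_0=\omega_0*\bar\psi$. By \eqref{lc} and \eqref{barpsi},
\begin{equation}\label{triv}
\int g|F|^2\lesssim\int\Psi_0|F|^2\lesssim K^C\mathcal E.
\end{equation}
Let $a=sG(\gamma(0))$ and $v_i=-\frac s2\partial_i(G\circ\gamma)(0)$. In multipliers we use
the same letters for the values of these affine functions at $\xi$, and we write
$m=a-|v|^2$. Since \eqref{parab} compares polynomials of bounded degree,
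$|v-\zeta_\xi|+|m|\lesssim K^{-N}$ on each $\theta$. Moreover, for complex $|V|\le10$,
\begin{gather}
\big\|sG(\gamma(V))-(a-2V\cdot v+(V\cdot V)\one)\big\|_0\lesssim K^{-N},\label{close}\\
\|KsG(\gamma(V))\|_\theta\lesssim\rho_\theta(V):=1+K|V-\zeta_\theta|^2.\label{ray2}
\end{gather}
The vectors $\one$, $K^{1/2}(v_i-\zeta_{\theta,i}\one)$ and
$K(a-2\zeta_\theta\cdot v+|\zeta_\theta|^2\one)$ are bounded in $\|\cdot\|_\theta$. Write the
frequency variable as $\lambda(\xi,1)$. It follows that any smooth function of $\lambda$,
$K^{1/2}(v-\zeta_\theta)$ and $Km$, suitably cut off, is a multiplier to which \eqref{lc}
applies for $F_\theta$.

\smallskip
\noindent{\bf Step 2: the current of \cite{OAI}.}
Let $\tau\in\R$ and $w=(w_0,w')\in\C\times\C^j$, and put $\sigma=w_0^2$, $V=w'/w_0$. Define
$U_0,\dots,U_j$, as functions of $(z,\tau,w)$, by applying to $F$ the multipliers
\[
(1,v_1,\dots,v_j)\,e^{-i\tau\lambda m}\,e^{-\lambda|w'-w_0v|^2}.
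\]
Consider the symmetric array of real constant vector fields
\[
C_{00}=a\cdot\nabla_z+\partial_\tau,\qquad C_{0k}=-v_k\cdot\nabla_z,\qquad
C_{kl}=\delta_{kl}\partial_t\qquad(1\le k,l\le j).
\]
With indices now running from $0$ to $j$, set
\[
\cD_k=\partial_{w_k}-i\sum_l\overline{w_l}\,C_{kl},\qquad
\cD_k'=\partial_{\overline{w_k}}-i\sum_lw_lC_{kl}.
\]
On the modes of $U$, the array $(C_{kl})$ acts as $i\lambda$ times the matrix of the form
$|w'-w_0v|^2$. The kernel of this matrix is spanned by $(1,v)$. Hence
\begin{equation}\label{system}
\sum_lC_{kl}U_l=0,\qquad\cD_kU_l=\cD_k'U_l=0.
\end{equation}
Let $X=\sum\overline{U_k}\cD_k$, $X'=\sum\overline{U_k}\cD_k'$ and $\cL=|X|^2+|X'|^2$.

We claim that $\cL$ is formally symmetric. Since $\overline{\cD_k'}$ annihilates
$\overline U$,
\[
\operatorname{div}X=\sum_k\cD_k\overline{U_k}
=-2i\sum_{k,l}\overline{w_l}\,C_{kl}\overline{U_k}=0.
\]
For real $\varphi$, \eqref{system} also gives
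\[
X(\overline X\varphi)=|X|^2\varphi+i\sum_{k,l}\overline{U_k}U_l\,C_{kl}\varphi,
\]
and the last sum is real. So $|X|^2\varphi=\operatorname{Re}X(\overline X\varphi)$ is in
divergence form. The same argument applies to $X'$, which proves the claim. For a function
$h(\tau,\sigma)$ the mixed derivatives cancel between $X$ and $X'$, leaving
\begin{equation}\label{lap}
\cL h=2|\sigma|\,|U_0|^2\Delta_{\tau,\sigma}h.
\end{equation}

\smallskip
\noindent{\bf Step 3: testing against the weight.}
Let $s_0=\log^2R$. Choose a smooth radial cutoff $\chi\ge0$, equal to one on $B_4$ and
supported in $B_5$. Choose a smooth radial $\varrho$ on $\C$ that vanishes on the unit disc,
with $\Delta\varrho\ge0$ compactly supported and $\Delta\varrho\ge1$ for
$2\le|\sigma|\le3$. With $b$ as in \eqref{bump} and $C_1$ large, set
\[
h=b(\tau/K)\,e^{C_1|\sigma|^2/K^2}\varrho(\sigma/s_0)\,\chi(\sigma/K),\qquad
\varphi=h\,\chi(V).
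\]
The Laplacian of the exponential factor absorbs the negative part of $\partial_\tau^2h$.
Thus
\begin{equation}\label{test}
\begin{aligned}
&\Delta h\ge b(\tau/K)\,s_0^{-2}(\Delta\varrho)(\sigma/s_0)\ge0&&\text{for }|\sigma|\le4K,\\
&|\Delta h|\lessapprox K^{-2}&&\text{for }4K\le|\sigma|\le5K.
\end{aligned}
\end{equation}
Put $\pi(w)=(s\sigma,\gamma(V))$ and $\Psi(z,w)=\omega_0*\psi(z,\pi(w))$. On the support of
$\varphi$, Lemma \ref{compare} and \eqref{lc} give
\begin{equation}\label{crude}
|\sigma|^{-C}\Psi_0\lessapprox\Psi\lessapprox|\sigma|^C\Psi_0,\qquad
|U|^2+|\nabla_wU|^2\lesssim K^C\omega_0*|F|^2.
\end{equation}

On functions independent of $\tau$, the operator $\cL$ is exactly the one in \eqref{adm},
with $\alpha=\overline U$, $\beta=iU$ and the map
\[
\Theta_0(w)=w_0^2a-2w_0w'\cdot v+(w'\cdot w')\one.
\]
On the other hand, $\Psi$ is the $\mu$-average of the functions
$\Psi_e=\omega_0*\psi_1(z,\pi(w)+e)$, and $\Psi_e$ is admissible for $\Theta(\pi(w)+e)$.
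This is meaningful after integration in $e$, because $(w,e)\mapsto\pi(w)+e$ is a
submersion. By \eqref{close}, the two maps differ by $O(K^{C-N})$ in $\|\cdot\|_0$,
together with two derivatives.

Every term in the difference of the two operators therefore carries a factor
$O(K^{C-N})$, one or two $z$ derivatives along $\|\cdot\|_0$-unit vectors, and at most one
$w$ derivative. Move the $w$ derivative off $\Psi_e$ by parts, and bound the $z$
derivatives of $\Psi_e$ by $\Psi_e$. Average in $e$, and use the symmetry of $\cL$,
\eqref{crude} and \eqref{triv}. For $N$ large this gives
\begin{equation}\label{weak}
\int\Psi\,\cL\varphi\,dz\,d\tau\,dw\lessapprox K^{C-N}\int\Psi_0|F|^2\lesssim\mathcal E.
\end{equation}
The terms of $\cL\varphi$ in which $\chi(V)$ is differentiated are supported in
$|V|\ge4$, $|\sigma|\ge s_0$. There the Gaussian improves the bound for $|U|^2$ in
\eqref{crude} by $e^{-cs_0}$, so these terms contribute $O(\mathcal E)$. Since
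$|\sigma|\,dw$ is a constant multiple of $|\sigma|^j\,d\sigma\,dV$, we conclude from
\eqref{lap}--\eqref{weak} that
\begin{equation}\label{updown}
\frac1K\int_{\substack{|\tau|\le K,\ |V|\le4\\2s_0\le|\sigma|\le3s_0}}\Psi_0|U_0|^2
\lessapprox\mathcal E+K^{j-3}\int_{\substack{|\tau|\le2K,\ |V|\le5\\4K\le|\sigma|\le5K}}
\Psi|U_0|^2.
\end{equation}
Both integrals are with respect to $dz\,d\tau\,d\sigma\,dV$.

\smallskip
\noindent{\bf Step 4: the two ends.}
For $|\sigma|\sim K$, the Gaussian is $e^{-\lambda|\sigma||V-v|^2}$. Step 1 and
Cauchy--Schwarz give, for every $k$,
\[
|U_0|^2\lesssim_k\sum_\theta\rho_\theta(V)^{-k}\,\omega_\theta*|F_\theta|^2.
\]
By \eqref{ray2} and Lemma \ref{compare},
$\omega_\theta*\Psi\lessapprox\rho_\theta(V)^C\,\omega_\theta*\Psi_0$. For large $k$ the
integral of $\rho_\theta^{C-k}$ is $O(K^{-j})$. So the right side of \eqref{updown} is
$\lessapprox\mathcal E$.

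For $|\sigma|\sim s_0$ and $|v|\le3$, the integral of the Gaussian over $|V|\le4$ is
$|\sigma|^{-j}$ times a positive function of $(\lambda,v)$. This function and its
reciprocal have bounded derivatives. Dividing by it and using \eqref{lc}, we see that
$F_\tau=e^{-i\tau\lambda m}F$ satisfies
\[
|F_\tau|^2\lessapprox\omega_0*\int_{|V|\le4}|U_0|^2\,dV.
\]
Hence $K^{-1}\int_{-K}^K\int\Psi_0|F_\tau|^2\lessapprox\mathcal E$. The same holds with
$K\partial_\tau F_\tau$ in place of $F_\tau$, because the multiplier $K\lambda m$ is
covered by Step 1. The Sobolev inequality in $\tau$ now gives
$\int\Psi_0|F|^2\lessapprox\mathcal E$. With \eqref{triv}, this proves \eqref{goal}.
\end{proof}

\section{A geometric lemma}\label{s5}

Let $\Omega$ be semialgebraic of bounded complexity, with $B_1\subset\Omega\subset B_E$.
Let $1\le s\le R$, and let $K\le R$ be large. Let $W\subset\partial\Omega$ be a compact
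semialgebraic set of bounded complexity, of dimension at most $j$, where $j\ge1$, and of
$d_s$-diameter at most $4$. Fix $\xi_0\in W$ and a Euclidean norm
$|\cdot|_0\sim\|\cdot\|_{\xi_0,s}$. In this section, lengths of gradients refer to this
norm. Fix a large integer $k$.

A \emph{patch for the chart $G$} is a set $\{\xi(y):|y|\le K^{-10}\}\subset W$, where
$\xi(y)\in W$, $\eta(y)\in B_1\subset\R^{n-1}$ and the affine functions $\ell(y)$ are
defined for $y\in\R^j$, $|y|\le2K^{-10}$, and satisfy
\begin{gather}
|\xi(y)-\xi(y')|_0\lesssim K|y-y'|,\qquad
|\partial^\alpha\eta|\lesssim K^{2|\alpha|}\quad(|\alpha|\le k),\label{p1}\\
\ell(y)\text{ has gradient }O(1),\qquad|\ell(y)-sG(\eta(y))|\le R^{-99},\label{p2}\\
\ell(y)[\xi(y')]=|y-y'|^2\big(1+O(K^{-5})\big).\label{p3}
\end{gather}

\begin{lemma}\label{geom}
Fix $\e>0$ and the charts of Lemma \ref{charts}. Then $W$ is covered by
\begin{itemize}
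\item[(a)] $O(R^\e)$ sets, each lying within $d_{Ks}$-distance $O(1)$ of a compact
semialgebraic set $Z\subset\partial\Omega$ of bounded complexity with $\dim Z<j$; and
\item[(b)] $O(K^{12j})$ patches for each chart.
\end{itemize}
\end{lemma}

\begin{proof}
Call $\xi\in W$ \emph{curved} if there is an affine function $\ell$, with gradient of
length at most $2$, such that
\begin{equation}\label{curved}
\ell[\xi]=0,\qquad\ell[\xi']\ge cK^{-1}|\xi'-\xi|_0^2\quad\text{for all $\xi'\in W$ near $\xi$}.
\end{equation}
Here $c$ is a small constant. The curved points form a semialgebraic set of bounded
complexity.

\smallskip
\noindent{\bf Case I: points that are not curved.}
Let $J(\xi)$ be the maximum of $|\det(v_1,\dots,v_n)|$ over the unit ball of
$\|\cdot\|_{\xi,Ks}$. This function is continuous and semialgebraic, and by \eqref{m1} it
has $O(\log R)$ dyadic ranges. Let $U$ be the set of non-curved points in one range, and
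let $Z$ be the boundary of $U$ relative to $W$. Then $Z$ is contained in the frontiers of
$U$ and $W\setminus U$, so $\dim Z<j$.

We first show that every $\xi\in U$ is within $|\cdot|_0$-distance $1/K$ of the convex hull
of $Z$. Otherwise there is a linear form $\Lambda$ of length one with
$\Lambda\xi\ge\Lambda\xi'+1/K$ for all $\xi'\in Z$. Maximize
\[
\Lambda\xi'+cK^{-1}|\xi'-\xi_0|_0^2
\]
over $\xi'\in\overline U$. For small $c$, a maximum point $\xi_*$ does not lie in $Z$. So it
lies in the interior of $U$ relative to $W$. Expanding the square about $\xi_*$ shows that
$\xi_*$ is curved, a contradiction.

By Carath\'eodory's theorem, $\xi=\sum_{i=0}^nc_i\xi^i+v$, where the sum is a convex
combination of points of $Z$ and $|v|_0\le1/K$. Then $\|v\|_{\xi,Ks}\lesssim1$ by
\eqref{m1}. Choose $\xi'=\xi^i$ with $c_i\ge\frac1{n+1}$. Every $\ell\in\Omega^*$ is
nonnegative at the other points $\xi^i$, so
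\[
\ell[\xi']+\frac1{Ks}\lesssim\ell[\xi]+\frac1{Ks}.
\]
Therefore $\|\xi'-\xi\|_{\xi,Ks}\lesssim1$ and
$\|\cdot\|_{\xi,Ks}\lesssim\|\cdot\|_{\xi',Ks}$. Since $J(\xi')\sim J(\xi)$, the two norms
are in fact equivalent. Thus $\|\xi'-\xi\|_{\xi',Ks}\lesssim1$, which is the reverse of
the displayed inequality. Hence $d_{Ks}(\xi,\xi')\lesssim1$, and $U$ is a set of type (a).

\smallskip
\noindent{\bf Case II: curved points.}
We first adjust $\ell$ so that it comes from a chart. By \eqref{m1}, $|\ell|\le C_1s$ on
$\Omega$. Choose $\ell_0\in\Omega^*$ with $\ell_0[\xi]=0$. The gradient of $s\ell_0$ is
$O(1)$, by the definition of $\|\cdot\|_{\xi,s}$. For $2C_1\le r\le8C_1$, the function
$\ell_r=\ell+rs\ell_0$ still satisfies \eqref{curved}, and $\ell_r[0]\sim s$. Put
\[
\delta(r)=-\min_\Omega\ell_r\big/\ell_r[0]\ge0.
\]
The quantity $-\min_\Omega\ell_r$ is nonincreasing in $r$ and at most $C_1s$. Also
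$C_1s\le\ell_{2C_1}[0]\le3C_1s$ and $\ell_{8C_1}[0]\ge7C_1s$. So $\delta(2C_1)\le1$ and
$\delta(8C_1)\le\frac37\delta(2C_1)$. By continuity,
$\delta(r)\in\{0,1,\frac12,\frac14,\dots\}$ for some $r$.

Replace $\ell$ by $s\ell_r/\ell_r[0]$. By Lemma \ref{charts}, it has gradient $O(1)$,
satisfies \eqref{curved} with a smaller constant, and lies within $R^{-99}$ of $sG(\eta)$
for some chart $G$ and some $|\eta|\le1$.

Fix $G$, and let $X$ be the set of points of $W$ admitting such a pair $(\ell,\eta)$. Choose
the pair semialgebraically on $X$. Apply Lemma \ref{regular} in $|\cdot|_0$-orthonormal
coordinates centered at $\xi_0$, with a large constant multiple of $K$ in place of $K$. By
\eqref{m1}, the points near the resulting set $Z$ form a set of type (a). The other points
are covered by $O(K^{12j})$ images of balls $|u-u_0|\le K^{-12}$. On $|u-u_0|\le c/K$, the
maps $\xi(u),\ell(u),\eta(u)$ have derivatives $O(K^{|\alpha|})$.

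By \eqref{curved}, the function $P(u,u')=\ell(u)[\xi(u')]$ vanishes to second order on the
diagonal, and $A=\frac12\partial_{u'}^2P(u_0,u_0)$ satisfies
$K^{-1}\lesssim A\lesssim K^2$. For $u,u'$ within $K^{-9}$ of $u_0$, Taylor's formula gives
\[
P(u,u')=A(u-u')\cdot(u-u')+O(K^{-6}|u-u'|^2).
\]
In the variable $y=A^{1/2}(u-u_0)$ we obtain \eqref{p1}--\eqref{p3}. The ball
$|u-u_0|\le K^{-12}$ is contained in $|y|\le K^{-10}$.
\end{proof}

\section{Induction on scales and dimension}\label{s6}

Let $\Omega$ be as in Section \ref{s5}, and let $\e>0$ be small. Suppose that finitely many
points $\xi_\nu\in\partial\Omega$ are given, and that
\begin{equation}\label{thin}
F_\nu\text{ has spectrum over }\{\xi:\|\xi-\xi_\nu\|_{\xi_\nu,R}\le R^{-\e}\}.
\end{equation}
A \emph{block} is a set of indices $\nu$. It has \emph{level} $s$ if its points $\xi_\nu$
have $d_s$-diameter at most one. For a family $\cP$ of disjoint blocks put
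\[
\cS(\cP)=\Big\|\Big(\sum_{I\in\cP}\Big|\sum_{\nu\in I}F_\nu\Big|^2\Big)^{1/2}\Big\|_p.
\]
If $\cP'$ arises by splitting each block into at most $m$ blocks, then
$\cS(\cP)\le m^{1/2}\cS(\cP')$. Also, $\cS$ is monotone and subadditive in the family. So
a family may be sorted into $m$ subfamilies, which are refined separately, at the cost of a
factor $m$.

\begin{proposition}\label{induct}
Let $0\le j\le n-1$ and $1\le S\le R$. Suppose that for each $I\in\cP$ there is a compact
semialgebraic $W_I\subset\partial\Omega$, of bounded complexity and dimension at most $j$,
such that $d_S(\xi_\nu,W_I)\lesssim1$ for all $\nu\in I$. Then $\cP$ has a refinement $\cP'$
into blocks of level $S$ with
\[
\cS(\cP)\lesssim R^{C\e}\cS(\cP').
\]
\end{proposition}

\begin{proof}
We induct on $j$, for all $\e$ and all complexity bounds at once. For $j=0$ the sets $W_I$
have bounded cardinality, and \eqref{m2} suffices. Let $j\ge1$.

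\smallskip
\noindent{\bf Step 1: moving $W_I$ close to the points.}
For $\xi\in W_I$, choose semialgebraically a linear map $A_\xi$ with
$\|A_\xi y\|_{\xi,S}\sim|y|$. Let $y$ run over a $cR^{-\e}$-net in a large fixed ball. For
each $y$, choose semialgebraically a point of $\partial\Omega$ in
$\xi+A_\xi B(y,cR^{-\e})$ whenever there is one. As $\xi$ varies, the closure of the set of
chosen points has dimension at most $j$ and bounded complexity. Every $\xi_\nu$ with
$\nu\in I$ is within $d_S$-distance $R^{-\e}$ of one of these $O(R^{n\e})$ sets. After
splitting the blocks, we may therefore assume that
\begin{equation}\label{near}
\text{for each $\nu\in I$ there is $\xi_\nu'\in W_I$ with $d_S(\xi_\nu,\xi_\nu')\le R^{-\e}$}.
\end{equation}
This property passes to smaller blocks.

\smallskip
\noindent{\bf Step 2: a recursion.}
Put $K=R^{\e^3}$, $K_1=R^{\e^2}$ and $\e_1=\e^{10}$. Let $\cQ(s)$ be the least constant such
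that every family of blocks of level $s$ satisfying \eqref{near} has a refinement of level
$S$ with $\cS(\cP)\le\cQ(s)\cS(\cP')$. By \eqref{m2}, $\cQ(s)\lesssim K_1^n$ if
$K_1s\ge S$. We claim that otherwise
\begin{equation}\label{rec}
\cQ(s)\lesssim R^{C\e_1}\big(\cQ(Ks)+K^C\cQ(K_1s)\big).
\end{equation}
In iterating \eqref{rec}, each branch has at most $\e^{-3}$ steps. At most $\e^{-2}$ of them
are of the second kind. Hence
\[
\cQ(1)\lesssim R^{C\e^7}K^{C/\e^2}K_1^n\le R^{C\e}.
\]
Any block splits into $O(1)$ blocks of level $1$, so it remains to prove \eqref{rec}.

For each block, intersect $W_I$ with the closed $d_s$-ball of radius $2$ about one of its
points $\xi_\nu$. Apply Lemma \ref{geom} to this set, with $\e_1$ in place of $\e$ and with
$k\gg\e^{-3}$. Split the block according to the set or patch containing $\xi_\nu'$.

The blocks of type (a) satisfy the hypothesis of the proposition with $j-1$ in place of
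$j$ and $Ks$ in place of $S$. Condition \eqref{thin} holds a fortiori with $\e_1$. By
induction, these blocks can be refined to level $Ks$ at the cost $R^{C\e_1}$. This gives
the first term in \eqref{rec}.

\smallskip
\noindent{\bf Step 3: the patches.}
At the cost $R^{\e_1}K^C$, we may assume that each remaining block lies in a single patch,
and that all these patches belong to the same chart $G$. Write $\xi_\nu'=\xi(y_\nu)$. Put
$K_2=K^{1/N}$, and suppose that in each block the points $y_\nu$ lie in a ball $B(y_0,r)$,
where $|y_0|\le K^{-10}$ and $K_1^{-2}\le r\le K^{-10}$. Initially this holds with
$r=K^{-10}$.

Let $\gamma(\zeta)$ be the Taylor polynomial of degree $k-1$ of $\eta(y_0+r\zeta)$. By
\eqref{p1}, its nonconstant coefficients are $O(K^{-8})$, and the remainder is
$O(R^{-100})$ for $|\zeta|\le1$. Let $\xi$ belong to the set in \eqref{thin}. By \eqref{m1}
and \eqref{near}, $|\xi-\xi(y_\nu)|_0\lesssim R^{-\e}$. So \eqref{p2} and \eqref{p3} give
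\[
\frac s{r^2}\,G(\gamma(\zeta))[\xi]
=\Big|\zeta-\frac{y_\nu-y_0}r\Big|^2+O\big(K^{-5}+r^{-2}R^{-\e}\big),\qquad|\zeta|\le1.
\]
The error is $O(K_2^{-N})$, and $K_2^N\le s/r^2\le R^2$.

Group the indices of the block around a maximal $rK_2^{-1/2}$-separated subset of the
points $y_\nu$. For each group, take the union of the sets in \eqref{thin}. These unions
form a $K_2$-parabolic family for $G$. By Proposition \ref{par}, applied to all blocks at
once, we may replace $r$ by $rK_2^{-1/2}$ with a logarithmic loss. After $O(N/\e)$
repetitions we have $r<K_1^{-2}$. By \eqref{p1}, \eqref{m1} and \eqref{near}, the blocks
then have level $K_1s$. This proves \eqref{rec}.
\end{proof}

Taking $W_I=\partial\Omega$ and $S=R$, we obtain the following.

\begin{corollary}\label{semi}
Assume \eqref{thin}. If every block of level $R$ has at most $m$ elements, then
\[
\Big\|\sum_\nu F_\nu\Big\|_p\lesssim R^{C\e}m^{1/2}
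\Big\|\Big(\sum_\nu|F_\nu|^2\Big)^{1/2}\Big\|_p.
\]
The constant depends only on $n$, $\e$, $E$ and the complexity of $\Omega$.
\end{corollary}

\section{Proof of the main theorem}\label{s7}

Let $\Omega$ be tame. After a dilation, $B_1\subset\Omega\subset B_E$. We call $1-\phi(\xi)$
the \emph{depth} of $\xi$. It equals $\min_{\ell\in\Omega^*}\ell[\xi]$. Fix a small $\e>0$.
We may assume that $\delta$ is small in the estimates below, since otherwise only boundedly
many pieces are involved.

There is a list of $O(\delta^{-C\e})$ semialgebraic convex bodies $\Omega'$, of bounded
complexity and with $B_1\subset\Omega'\subset\Omega$, such that each $\xi$ of depth
$\sim\delta$ satisfies
\begin{equation}\label{approx}
\xi+cM(\xi)\subset\Omega'\qquad\text{for some $\Omega'$ in the list.}
\end{equation}
Indeed, by John's theorem, $\xi+cM(\xi)$ lies in the convex hull of $2n$ points of
$\xi+\frac12M(\xi)$. These points have depth $\gtrsim\delta$. By Definition \ref{tame} and
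Carath\'eodory's theorem, each lies in the convex hull of $n+1$ sets from a fixed
collection of $O(\delta^{-\e})$. Let $\Omega'$ be the convex hull of $B_1$ and these
$2n(n+1)$ sets.

For $\xi_\nu$ of depth $\sim\delta$, let $\|z\|_\nu=\sup_{\xi\in\theta_\nu}|z[\xi]|$, with
kernel $\omega_\nu$. Then $\delta|z|\lesssim\|z\|_\nu\lesssim|z|$. Take $\Omega'$ as in
\eqref{approx} for $\xi_\nu$, and let $\ell\in(\Omega')^*$ vanish where the ray through
$\xi_\nu$ meets $\partial\Omega'$. Then $\ell[\xi_\nu]\lesssim\delta$, and $\ell\ge0$ on
$\xi_\nu+cM(\xi_\nu)$. So $\|\ell\|_\nu\lesssim\delta$. By Lemma \ref{charts}, the norm is
adapted to $(G,1/\delta)$ for one of $O(\delta^{-C\e})$ charts. Lemma \ref{max} now gives
\begin{equation}\label{planks}
\big\|\sup_\nu\omega_\nu*g\big\|_{L^n(\R^{n+1})}\lesssim\delta^{-C\e}\|g\|_n,\qquad
\big\|\sup_\nu\omega_\nu*g(\cdot,0)\big\|_{L^n(\R^n)}\lesssim\delta^{\frac1n-C\e}\|g\|_n.
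\end{equation}

\begin{proof}[Proof of Theorem \ref{square}]
By a smooth partition of unity, split each $F_\nu$ into $O(\delta^{-C\e})$ functions $F$.
Each has spectrum over a set $\xi+\delta^{2\e}M(\xi)$ with $\xi\in\theta_\nu$, and satisfies
$|F|^2\lesssim\delta^{-C\e}\omega_\nu*|F_\nu|^2$. Sort these functions according to the body
$\Omega'$ that \eqref{approx} assigns to $\xi$. Fix $\Omega'$, and mark its norms and
metrics with a prime.

Let $R=\delta^{2\e-1}$, and let $\bar\xi\in\partial\Omega'$ be the radial projection of
$\xi$. Then $|\bar\xi-\xi|\lesssim\delta$. By \eqref{m1} and \eqref{approx}, the set
$\xi+\delta^{2\e}M(\xi)$ lies within $O(\delta^{2\e})$ of $\bar\xi$ in the norm
$\|\cdot\|'_{\bar\xi,R}$. So \eqref{thin} holds for $\Omega'$ and the points $\bar\xi$.

Since $\Omega'\subset\Omega$, we have $d_R\le d_R'$. By \eqref{m2}, the points $\xi_\nu$
belonging to a block of level $R$ thus lie in $O(\delta^{-C\e})$ unit balls of the metric
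$d_{1/\delta}$. At depth $\sim\delta$, the norms for $s=1/\delta$ and $s=\infty$ are
equivalent. By disjointness, each such ball contains $O(1)$ of the points $\xi_\nu$.
Corollary \ref{semi} therefore applies with $m\lesssim\delta^{-C\e}$. Finally, the first
estimate in \eqref{planks} and duality give
\[
\Big\|\sum_\nu\omega_\nu*|F_\nu|^2\Big\|_{p/2}
\lesssim\delta^{-C\e}\Big\|\sum_\nu|F_\nu|^2\Big\|_{p/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a maximal family of interior points $\xi_\nu$ for which the sets
$\xi_\nu+\frac1{10n}M(\xi_\nu)$ are disjoint. Then the sets
$\xi_\nu+\frac3{10n}M(\xi_\nu)$ cover the interior of $\Omega$, and the sets $\theta_\nu$
have bounded overlap. So there is a smooth partition of unity $\{\chi_\nu\}$ with
$\chi_\nu$ adapted to $\theta_\nu$. Let $\beta\in C_c^\infty(\frac14,4)$ equal one on
$[\frac12,2]$. For $f$ on $\R^n$, define $T_\nu f$ on $\R^{n+1}$ by
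\[
\widehat{T_\nu f}(\xi,\lambda)=\beta(\lambda)\chi_\nu(\xi/\lambda)\widehat f(\xi).
\]
Then $T_\nu f(z)=\int k_\nu(z-(x,0))f(x)\,dx$, where for every $k$,
\begin{equation}\label{kernel}
|k_\nu(z)|\lesssim_k\omega_\nu(z)(1+\|z\|_\nu)^{-k}.
\end{equation}
For dyadic $\delta$, let $T_\delta$ be the sum of the $T_\nu$ for which $\xi_\nu$ has depth
in $(\delta,2\delta]$. There are $O(\delta^{-n})$ terms. We claim that
\begin{equation}\label{layer}
\|T_\delta f\|_{L^p(\R^{n+1})}\lesssim\delta^{1-\frac1p-C\e}\|f\|_p.
\end{equation}

Let $g\ge0$ with $\|g\|_n=1$. Put $g_\nu=\omega_\nu*g$ and $g^*(x)=\sup_\nu g_\nu(x,0)$,
with $\nu$ restricted to this layer. By \eqref{lc},
$\int g|T_\nu f|^2\lesssim\int g_\nu|T_\nu f|^2$. For dyadic $r$, let $f_r$ be the
restriction of $f$ to $\{g^*\ge c\,\delta^{10n\e}r\}$. If $g_\nu(z)\sim r$ and
$\|z-(x,0)\|_\nu\le\delta^{-\e}$, then $x$ belongs to this set. So by \eqref{kernel} we may
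replace $T_\nu f$ by $T_\nu f_r$ on $\{g_\nu\sim r\}$, with an error that decreases rapidly
in $\delta$. Plancherel's theorem gives
$\sum_\nu\|T_\nu f_r\|_2^2\lesssim\delta\|f_r\|_2^2$. Consequently, by \eqref{planks},
\begin{align*}
\sum_\nu\int g|T_\nu f|^2
&\lesssim\delta\sum_rr\|f_r\|_2^2+\delta^2\|f\|_p^2\\
&\lesssim\delta^{1-C\e}\int g^*|f|^2+\delta^2\|f\|_p^2
\lesssim\delta^{1+\frac1n-C\e}\|f\|_p^2.
\end{align*}
Since $\frac12(1+\frac1n)=1-\frac1p$, duality and Theorem \ref{square} give \eqref{layer}.

Suppose now that $\widehat f$ is supported in $\{\frac12\le\phi\le2\}$. Integrating by parts
in $\int_{\phi(\xi)}^\infty e^{it\lambda}\beta(\lambda)\,d\lambda$, we obtain
\begin{equation}\label{repr}
e^{it\phi(D)}f=\beta_0(t)f-2\pi i\,t\sum_\delta T_\delta f(\cdot,t),\qquad
\beta_0(t)=-\int_2^\infty e^{it\lambda}\beta'(\lambda)\,d\lambda.
\end{equation}
Here $\beta_0$ is a Schwartz function with $\beta_0(0)=1$. By \eqref{kernel}, $T_\delta f$
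decreases rapidly for $|t|\ge\delta^{-1-\e}$. So \eqref{layer} bounds the contribution of
$T_\delta$ on $\{|t|\le R\}$ by
$\min\{R,\delta^{-1}\}\,\delta^{1-\frac1p-C\e}\|f\|_p$. Summing in $\delta$ gives
\begin{equation}\label{final}
\|e^{it\phi(D)}f\|_{L^p(\R^n\times[-R,R])}\lesssim R^{\frac1p+C\e}\|f\|_p.
\end{equation}

By \eqref{layer}, \eqref{repr} and Bernstein's inequality in $t$, we also have
$\|e^{it\phi(D)}f-f\|_p\lesssim|t|\,\|f\|_p$. Decompose dyadically in frequency and
rescale. Use \eqref{final} for frequencies above $1/R$, and the last estimate for
frequencies below $1/R$. This extends \eqref{final} to all $f$ with $\widehat f$ supported
in a fixed ball.

Rescaling once more and summing the Littlewood--Paley pieces proves the theorem at $p_c$.
Smaller exponents follow by interpolation with $L^2$. If $\phi$ is smooth, the angular
decomposition of \cite{SSS}, which uses no curvature, bounds $e^{it\phi(D)}$ on $L^\infty$
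by $O(R^{(n-1)/2})$ at frequency $R$, for $1\le t\le2$. Interpolation then gives
\eqref{LS} for the exponents above $p_c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cone}]
On the support of $\chi$ we have $(\lambda-\phi)_+^\alpha=m(\lambda-\phi)$, where
$|\check m(t)|\lesssim(1+|t|)^{-1-\alpha}$. With $H=\chi(D)F$, the operator in question is
\[
F\longmapsto\int\check m(t-t')\,e^{i(t-t')\phi(D)}H(\cdot,t')\,dt'.
\]
Consider the part with $1+|t-t'|\sim R$, on time intervals of length $R$. By \eqref{final}
and the inequalities of Minkowski and H\"older, its norm on $L^p$ is
$O(R^{-1-\alpha}R^{\frac1p+C\e}R^{1-\frac1p})$. This is summable over dyadic $R$ when $\e$
is small. Duality and interpolation give the stated range. The second multiplier is the
restriction of the first to $\lambda=1$, for suitable $\chi$, so de Leeuw's theorem applies.
\end{proof}

\end{document}
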